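\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\he}{\dagger}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}

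\begin{document}

\title[Regularity of Bessel distributions]{Regularity of Bessel distributions\\ for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue for generic representations of Harish-Chandra's regularity theorem: every
Bessel distribution of a connected reductive group over a non-archimedean local field is a locally
integrable function. There is no condition on the group or on the characteristic of the field, and
the function is locally $L^p$ for an explicit $p>1$.

The proof writes each Bessel distribution as an average of a vector in the Hermitian dual of the
Gelfand--Graev representation, and controls that average with a power saving for Kloosterman
integrals. It also yields the density of regular Kloosterman integrals, an analogue of Howe's
finiteness conjecture, and nontrivial bounds for the long element Kloosterman sums of all
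Chevalley groups.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

An irreducible representation of a reductive $p$-adic group $G$ can be recorded by a distribution
on $G$ in two ways:
\begin{itemize}
\item by its character, which is invariant under conjugation,
\item when it is generic, by a Bessel distribution, which is made from two Whittaker functionals
and transforms by a character under a maximal unipotent subgroup on either side.
\end{itemize}
Over fields of characteristic zero, Harish-Chandra \cite{HC} proved that characters are locally
integrable functions. Bessel distributions replace characters in the Kuznetsov trace formula, and
Bessel functions are a main tool in the study of Shahidi's local coefficients, see for instance
\cite{CST}. That Harish-Chandra's theorem should hold for them as well has been expected since
the work of Baruch \cite{Bar1,Bar2,Bar3}. We prove it for all reductive groups.

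Our starting point is the treatment of genericity by Opdam and Solleveld \cite[\S 6]{OpSo}. They
regard the compact and the smooth Gelfand--Graev representation as Hermitian duals of one another.
In a simply generic Bernstein block they match both with explicit modules over an affine Hecke
algebra. (The generalized injectivity conjecture, which motivated their work, was then proven in
\cite{Sol}.) A Bessel distribution amounts to a homomorphism from the first of these
representations to the second. So in such blocks \cite{OpSo} describes the space of Bessel
distributions algebraically. Here we determine, in every block, what its elements look like on $G$.\\

\textbf{Bessel distributions}

Let $F$ be any non-archimedean local field and let $G$ be a connected reductive $F$-group that is
not compact modulo its centre. Let $P = MU$ and $P^- = MU^-$ be opposite minimal parabolic subgroups,
and let $\xi$ and $\xi^-$ be nondegenerate characters of $U$ and $U^-$. A distribution on $G$ is
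\emph{equivariant} if it transforms like a function $j$ with
\[
j(vgu) = \xi^-(v) \, j(g) \, \xi (u) \qquad v \in U^-, g \in G, u \in U.
\]
A representation $\pi$, with a Whittaker functional on $\pi$ and one on its Hermitian dual
$\pi^\he$, gives such a distribution (Definition \ref{def:5.1}). One often uses $U$ on both sides,
which differs from our convention by a translation with the longest Weyl element.

On the big cell $G_0 = U^- M U$ we put $D(vmu) = \delta (m)^{1/2}$, where $\delta$ is the modular
character of $P$. Write the sum of the positive roots, with multiplicities, as
$\sum_\alpha n_\alpha \alpha$ in terms of the simple roots, and define
\[
\kappa = \max\nolimits_\alpha n_\alpha , \qquad
\eta = \left\{ \begin{array}{ll} 1/2 & \text{if char}(F) \neq 2, \\
1/4 & \text{if char}(F) = 2. \end{array} \right.
\]

\begin{thmintro}\label{thm:A}
\textup{(see Theorem \ref{thm:5.2})}\\
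Let $J$ be a Bessel distribution of a finite length $G$-representation or, more generally, an
equivariant distribution supported on finitely many Bernstein blocks.
\enuma{
\item $J$ is given by a locally integrable function $j$ on $G$, which is locally constant on $G_0$.
\item For every $\theta < \eta / \kappa$, the function $D^{1-\theta} j$ is bounded on compact
subsets of $G$. Hence $j$ is locally $L^p$ for $1 \leq p < \kappa / (\kappa - \eta)$.
\item There is a smooth Whittaker function $W$ for $(U^-,\xi^-)$ such that, for $g \in G_0$, the value
$j(g)$ is the integral of $W(gu) \xi (u)^{-1}$ over any sufficiently large compact open subgroup of $U$.
}
\end{thmintro}

Let us compare this with earlier work. For quasi-split groups, Baruch \cite{Bar2} showed that
Bessel distributions are locally constant on the big cell. He proved part (a) for $GL_2$ \cite{Bar1}
and for $GL_3$ \cite{Bar3}. The integrals in part (c) were shown to stabilize for $GL_n$ in
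\cite{Bar4} and for split groups by Lapid and Mao \cite{LaMa1}. For $GL_n$, Chai \cite{Cha} compared
the two resulting notions of Bessel function, and Miao \cite{Mia} obtained their local
integrability. We are not aware of a proof of part (a) for any other family of groups of
unbounded rank.\\

\textbf{Kloosterman integrals}

The geometric counterparts of Bessel functions are the Kloosterman integrals
\[
O_f (g) = \int_{U^- \times U} f(vgu) \, \xi^- (v)^{-1} \xi (u)^{-1} \, dv \, du \qquad
f \in C_c^\infty (G), g \in G_0 .
\]
Without the characters they have size about $D(g)^{-1}$, see \cite{DaRe}. That just fails to be
locally integrable, so Theorem \ref{thm:A} requires cancellation.

\begin{thmintro}\label{thm:B}
\textup{(see Theorems \ref{thm:3.3} and \ref{thm:6.1})}
\enuma{
\item For $f \in C_c^\infty (G)$ and $\theta < \eta / \kappa$, the function $D^{1-\theta} O_f$ is
bounded on $G_0$.
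\item For a Chevalley group over $\Q_p$, the long element Kloosterman sum with modulus $c$ and
parameters $a_\alpha \neq 0$, $b_\alpha$ is bounded by
\[
C \, \prod\nolimits_\alpha |a_\alpha |_p^{-1/2} \; c^{1 - 1/(2\kappa) + \epsilon} .
\]
Here $C$ depends only on the root system and on $\epsilon > 0$, and not on $p$.
}
\end{thmintro}

For $SL_2$ part (b) has the exponent of Weil's bound. Nontrivial bounds were known for $GL_3$
\cite{Ste}, for $Sp_4$ \cite{Man} and for $GL_n$ \cite{Mia,BlMa}. For $GL_n$ we have
$\kappa = \lfloor n^2/4 \rfloor$, so our saving is of the same order as that in \cite{BlMa}.\\

\textbf{Harmonic analysis of equivariant distributions}

Several basic theorems about characters and orbital integrals now acquire Whittaker analogues.

\begin{thmintro}\label{thm:C}
\textup{(see Corollaries \ref{cor:5.3}, \ref{cor:5.4} and \ref{cor:5.5})}
\enuma{
\item If $O_f$ vanishes on $G_0$, then every equivariant distribution vanishes on $f$.
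\item The equivariant distributions supported on one Bernstein block, restricted to a compact open
subset of $G$, form a finite dimensional space.
\item Nonzero Bessel distributions of inequivalent irreducible representations have linearly
independent restrictions to $G_0$.
}
\end{thmintro}

For $GL_n$, part (a) is a theorem of Jacquet \cite{Jac}. Part (b) is analogous to Howe's conjecture,
which was proven by Clozel \cite{Clo}.\\

\textbf{About the proofs}

We use neither germ expansions nor coordinates on Kloosterman sets. As in Stevens' work \cite{Ste},
we average over a compact torus. That gives cancellation wherever a simple root coordinate of
$u \in U$ is large. It remains to see that these coordinates are rarely all small. We write their
distribution as an average of Jacquet integrals, most of which vanish. This use of Jacquet
integrals is inspired by Sakellaridis--Venkatesh \cite[\S 6.3]{SaVe} and by Beuzart-Plessis
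\cite[Appendix B]{Beu}, who obtains an estimate of the same kind as Proposition \ref{prop:2.3},
with an unspecified exponent.

In Section \ref{sec:GG} we show that the average of a Whittaker function is locally a Kloosterman
integral. This extends results of \cite{Bar4,LaMa1} to all groups, with a short proof. The
last step is a duality argument which shows that every $J$ as in Theorem \ref{thm:A} is such an
average, as a distribution on all of $G$. In particular no part of $J$ is concentrated on the
smaller Bruhat cells.

\section{Preliminaries}
\label{sec:prelim}

Our references for the representation theory of $p$-adic groups are \cite{BeDe,Ren,Wal}. We write
$X \ll Y$ when $|X|$ is at most a constant times $Y$, and $X \asymp Y$ when $X \ll Y \ll X$.

Let $\mf o$ be the ring of integers of $F$, with maximal ideal $\mf p$ of index $q$. Fix a character
$\psi$ of $F$ that is trivial on $\mf o$ and not on $\mf p^{-1}$. We identify $F$-groups with their
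groups of $F$-points. Let $A$ be a maximal split torus of $G$ with centralizer $M$, let $P = MU$ and
$P^- = MU^-$ be as above, and let $\Delta \neq \emptyset$ be the set of simple roots of $A$ for $P$.
The big cell $G_0$ is open and its complement has measure zero. On $G_0$ we have
\begin{equation}\label{eq:1.1}
dg = \delta (m) \, dv \, dm \, du \qquad g = vmu, \; v \in U^-, m \in M, u \in U .
\end{equation}
There is a compact set $\Omega \subset G$ with $G = U^- A \Omega = U A \Omega$.

For $\alpha \in \Delta$ the group $U$ surjects onto the $F$-vector space $U_\alpha / U_{2\alpha}$.
Composing with a nonzero linear form gives a homomorphism $x_\alpha : U \to F$. Similarly we get
$x_\alpha^- : U^- \to F$ from $-\alpha$. By nondegenerate characters we mean those of the form
\[
\xi (u) = \psi \big( \sum\nolimits_{\alpha \in \Delta} x_\alpha (u) \big) , \qquad
\xi^- (v) = \psi \big( \sum\nolimits_{\alpha \in \Delta} x^-_\alpha (v) \big) .
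\]
The set $\Delta$ is a basis for the character lattice of the image of $A$ in the adjoint group.
Conjugation by that torus provides, for every $y \in (F^\times)^\Delta$, an automorphism $\mf c_y$
of $G$. It is the identity on $M$ and satisfies
\begin{equation}\label{eq:1.2}
x_\alpha (\mf c_y u) = y_\alpha x_\alpha (u) , \qquad
x_\alpha^- (\mf c_y v) = y_\alpha^{-1} x^-_\alpha (v) .
\end{equation}
Conjugation by $a \in A$ is the case $y_\alpha = \alpha (a)$. We write $\xi_y = \xi \circ \mf c_y$.

Choose compact open subgroups $U(1) \subset U(2) \subset \cdots$ with union $U$, all stable under
$\mf c_s$ for $s \in (\mf o^\times)^\Delta$. For a smooth representation $(\pi,V)$, let $V_{U,\xi}$
be the largest quotient on which $U$ acts by $\xi$. The functor $V \mapsto V_{U,\xi}$ is exact. We put
\[
e_n \zeta = \vol (U(n))^{-1} \int_{U(n)} \xi (u)^{-1} \pi (u) \zeta \, du \qquad \zeta \in V .
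\]
The vectors $\zeta$ and $e_n \zeta$ have the same image in $V_{U,\xi}$. That image is zero if and
only if $e_n \zeta = 0$ for large $n$. On spaces of functions, $G$ acts by right translations $R(g)$.

Let $Q = LN \supset P$ be a standard parabolic subgroup, with opposite $Q^- = LN^-$. Put $d = \dim N$
and let $\omega_Q$ span the line $\bigwedge^d \mf n^- \subset \bigwedge^d \mf g$. The projection
$\mf g \to \mf g / \mf q \cong \mf n^-$ induces a linear form $\ell_Q$ on $\bigwedge^d \mf g$, with
$\ell_Q (\omega_Q) = 1$. The function
\[
D_Q (g) = | \ell_Q (\Ad (g^{-1}) \omega_Q) |^{1/2}
\]
is continuous on $G$ and positive on the open set $Q^- U$. With
$\delta_Q (m) = |\det \Ad (m) |_{\mf n}|$, it satisfies
\begin{equation}\label{eq:1.3}
D_Q (vmgu) = \delta_Q (m)^{1/2} D_Q (g) \qquad v \in U^-, m \in M, u \in U .
\end{equation}
On $G_0$, $D_P$ is the function $D$ from the introduction. With the norm defined by a lattice in
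$\bigwedge^{\dim U} \mf g$, we also put
\[
H(g) = \| \Ad (g^{-1}) \omega_P \|^{1/2} .
\]
This function is right invariant under a compact open subgroup, $H \asymp 1$ on compact sets, and
$H(vmg) = \delta (m)^{1/2} H(g)$. On $U$ it is bounded below, because $D_P \ll H$. The convergence of
standard intertwining integrals \cite[\S IV.2]{Wal} says that
\begin{equation}\label{eq:1.4}
\int_U H(u)^{-1-\epsilon} du < \infty \qquad \text{for all } \epsilon > 0 .
\end{equation}
Hence $\{ u \in U : H(u) \leq X \}$ is compact, of volume $\ll X^{1+\epsilon}$.

For a compact set $C \subset G$ and $m \in M$, $u \in U$ we will often use:
\begin{equation}\label{eq:1.5}
\begin{array}{l}
\{ v \in U^- : vmu \in C \} \text{ has volume at most } \vol (U^- \cap C C^{-1}), \\
\text{and it is empty unless } H(u) \asymp D(m)^{-1} .
\end{array}
\end{equation}

\begin{lem}\label{lem:1.1}
For $s < 1$ the function $D^{-s}$ is locally integrable on $G$.
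\end{lem}
\begin{proof}
Let $C \subset G$ be compact and fix $u \in U$. If $m_1 u$ and $m_2 u$ lie in $U^- C$, then
$m_1 m_2^{-1}$ lies in the projection of $P^- \cap C C^{-1}$ to $M$. So the $m \in M$ with
$mu \in U^- C$ form a set of bounded volume. By \eqref{eq:1.1} and \eqref{eq:1.5},
$\int_C D(g)^{-s} dg \ll \int_U H(u)^{s-2} du$. That is finite by \eqref{eq:1.4}.
\end{proof}

The next lemma is the standard argument behind the heredity of Whittaker models \cite{Rod,CaSha}.

\begin{lem}\label{lem:1.2}
Let $Q = LN$ be a standard parabolic subgroup and let $f \in C_c^\infty (G)$. For all sufficiently
large compact open subgroups $N^-_0 \subset N^-$ and all large $n$, the function
\[
g \mapsto \int_{N_0^-} \int_{U(n)} f(vgu) \xi (u)^{-1} du \, dv
\]
has compact support contained in $Q^- U$.
\end{lem}
\begin{proof}
The set $Z = G \setminus Q^- U$ is closed and stable under $N^- \times U$. It suffices to show that
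the coinvariants of $C_c^\infty (Z)$ for the character $1 \otimes \xi$ of $N^- \times U$ vanish. By
exactness and the Bruhat decomposition we may replace $Z$ by one double coset $Q^- w U$, where
$w \neq 1$ has minimal length in its coset for the Weyl group of $L$.

Pick $\beta \in \Delta$ with $w \beta < 0$. As $w^{-1}$ keeps the positive roots of $L$ positive,
$w\beta$ is not a root of $L$. Hence $w U_\beta w^{-1} \subset N^-$. The $N^-$-coinvariants of
$C_c^\infty (Q^- w U)$ form the $U$-representation compactly induced from the representation
$C_c^\infty (L)$ of $U \cap w^{-1} Q^- w$. The group $U_\beta$ acts trivially on $C_c^\infty (L)$,
while $\xi |_{U_\beta} \neq 1$. So the $(U,\xi)$-coinvariants are zero.
\end{proof}

\begin{lem}\label{lem:1.3}
Let $K \subset G$ be a compact open subgroup and let $b \geq 1$. There is a compact open subgroup
$K'$, with $\xi$ trivial on $K' \cap U$, that has the following property. If a vector in a smooth
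$G$-representation is fixed by $\mf c_y (K)$ for some $y$ with all $|y_\alpha| \leq b$, then its average
over $K' \cap U$ is fixed by $K'$.
\end{lem}
\begin{proof}
The map $\mf c_y^{-1}$ fixes $M$, and multiplies suitable coordinates on $U^-$ by monomials in $y$ with
nonnegative exponents. Hence one neighborhood of 1 in $P^-$ is contained in all the groups
$\mf c_y (K)$ under consideration. Take $K' = (K' \cap U)(K' \cap P^-)$ so small that $K' \cap P^-$ lies
in that neighborhood and $\xi$ is trivial on $K' \cap U$. For a vector fixed by $K' \cap P^-$, the
averages over $K' \cap U$ and over $K'$ agree.
\end{proof}

\section{Oscillatory integrals over unipotent subgroups}
\label{sec:osc}

We measure the simple root coordinates of $u \in U$ by
\[
h(u) = \prod\nolimits_{\alpha \in \Delta} \max (1, |x_\alpha (u)|) .
\]
The goal of this section is to show that $h(u)$ is large for most $u$ with $H(u)$ large. We start with
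the stability of Jacquet integrals \cite{CaSha}, in a form that is uniform in the character.

\begin{lem}\label{lem:2.1}
For every compact open subgroup $K \subset G$ there is an $n$ with the following property. Let
$y \in (\mf o \setminus \{0\})^\Delta$ and let $f$ be a function on $U^- \backslash G / K$ whose
restriction to $U$ has compact support. Then
\[
\int_U f(u) \xi_y (u)^{-1} du = \int_{\mf c_y^{-1} U(n)} f(u) \xi_y (u)^{-1} du .
\]
\end{lem}
\begin{proof}
Let $K'$ be as in Lemma \ref{lem:1.3} for $b = 1$. Cover $\Omega$ by finitely many cosets $g_i K'$.
The indicator function of $U^- a g_i K'$, with $a \in A$, is a multiple of
$g \mapsto \int_{U^-} 1_{g_i K'} (a^{-1} v g) dv$. Apply Lemma \ref{lem:1.2} to $Q = P$ and the
functions $1_{g_i K'}$. We find $n_0 \leq n$ such that $e_{n_0}$ sends all these indicator functions to
functions supported in $P^- U(n)$. We may assume that $K' \cap U \subset U(n_0)$.

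Every function $f'$ on $U^- \backslash G / K'$ is a locally finite combination of such indicator
functions, so $e_{n_0} f'$ is supported in $P^- U(n)$. For $n' \geq n$ that gives
\begin{equation}\label{eq:2.1}
\int_{U(n')} f' \xi^{-1} = \int_{U(n')} (e_{n_0} f') \xi^{-1} = \int_{U(n)} (e_{n_0} f') \xi^{-1}
= \int_{U(n)} f' \xi^{-1} .
\end{equation}
The function $f \circ \mf c_y^{-1}$ is left $U^-$-invariant and right $\mf c_y (K)$-invariant. By Lemma
\ref{lem:1.3} its average $f'$ over $K' \cap U$ is $K'$-invariant. This averaging does not change the
outer terms of \eqref{eq:2.1}, so they are also equal for $f \circ \mf c_y^{-1}$. Now take $n'$ large and
substitute $\mf c_y u$ for $u$.
\end{proof}

\begin{lem}\label{lem:2.2}
For $u$ in a compact subset of $U$ and $y \in (\mf o \setminus \{0\})^\Delta$, we have
$H(\mf c_y^{-1} u) \ll \prod_{\alpha \in \Delta} |y_\alpha|^{-n_\alpha}$.
\end{lem}
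\begin{proof}
Denote the action of $\mf c_y$ on $\bigwedge^{\dim U} \mf g$ also by $\mf c_y$. Then
\[
H(\mf c_y^{-1} u)^2 = \| \mf c_y^{-1} \, \Ad (u^{-1}) \, \mf c_y \, \omega_P \| , \qquad
\mf c_y \omega_P = \prod\nolimits_\alpha y_\alpha^{-n_\alpha} \, \omega_P .
\]
Every weight of $\bigwedge^{\dim U} \mf g$ has the form $\sum_\alpha k_\alpha \alpha$ with
$k_\alpha \leq n_\alpha$. Hence the operator norm of $\mf c_y^{-1}$ is
$\ll \prod_\alpha |y_\alpha|^{-n_\alpha}$.
\end{proof}

For $0 < t < 1$, let $\nu_t$ be the probability measure $(1 - q^{-t}) \sum_{k \geq 0} q^{-kt} \mu_k$
on $\mf o$, where $\mu_k$ is the Haar measure of $\mf p^k$ with total mass 1. The integral of
$y \mapsto \psi (xy)$ against $\mu_k$ is 1 if $|x| \leq q^k$ and is 0 otherwise. Summing over $k$,
we find that its integral against $\nu_t$ is $\max (1,|x|)^{-t}$. Therefore
\begin{equation}\label{eq:2.2}
h(u)^{-t} = \int_{(\mf o \setminus \{0\})^\Delta} \xi_y (u)^{-1} \, d\nu_t^\Delta (y)
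\qquad u \in U,
\end{equation}
where $\nu_t^\Delta$ is the product measure. We also note that
\begin{equation}\label{eq:2.3}
\int_{\mf o} |y|^{-s} d\nu_t (y) \ll \sum\nolimits_{k \geq 0} q^{k(s-t)} < \infty \qquad
\text{for } 0 \leq s < t .
\end{equation}

\begin{prop}\label{prop:2.3}
Let $b > 1$ and $\theta < \eta / \kappa$. Uniformly in $X > 0$ and $u_0 \in U$:
\[
\int_{\{ u \in U : X \leq H(u) \leq bX \}} h(u_0 u)^{-\eta} \, du \; \ll \; X^{1 - \theta} .
\]
\end{prop}
\begin{proof}
Since $H$ is bounded below on $U$, we may assume that $X \geq 1$. Let $f$ be the indicator function of
$\{ g \in G : X \leq H(g) \leq bX \}$. It is left $U^-$-invariant, and right invariant under a compact
open subgroup that does not depend on $X$. Put $I(y) = \int_U f \xi_y^{-1}$. As
$\xi_y (u_0 u) = \xi_y (u_0) \xi_y (u)$, \eqref{eq:2.2} shows that the integral in the statement is at
most $\int |I(y)| \, d\nu_\eta^\Delta (y)$.

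By \eqref{eq:1.4} we always have $I(y) \ll X^{1+\epsilon}$. By Lemmas \ref{lem:2.1} and \ref{lem:2.2},
$I(y) = 0$ unless
\[
X \ll \prod\nolimits_\alpha |y_\alpha|^{-n_\alpha} \leq \prod\nolimits_\alpha |y_\alpha|^{-\kappa} .
\]
By \eqref{eq:2.3} and Markov's inequality, the set of such $y$ has measure $\ll X^{-s/\kappa}$ for every
$s < \eta$. Choose $s$ and $\epsilon$ with $s / \kappa - \epsilon \geq \theta$.
\end{proof}

\section{Kloosterman integrals}
\label{sec:Kloost}

Let $f \in C_c^\infty (G)$. For $m$ in a compact subset of $M$, the pairs $(v,u)$ with
$f(vmu) \neq 0$ stay in a compact subset of $U^- \times U$, by \eqref{eq:1.4} and \eqref{eq:1.5}. Hence
$O_f$ is a well-defined locally constant function on $G_0$, and
$O_f (vgu) = \xi^- (v) O_f (g) \xi (u)$.

We need the classical stationary phase estimate in one variable.

\begin{lem}\label{lem:3.1}
Fix $r \geq 1$. For $x,x' \in F$:
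\[
\int_{1 + \mf p^r} \psi (sx + s^{-1} x') \, ds \; \ll \; \max (1,|x|,|x'|)^{-\eta} .
\]
\end{lem}
\begin{proof}
By symmetry we may assume that $|x'| \leq |x| = q^k$, and also that $k \geq 2r$. Put
$l = \lceil k/2 \rceil$. For $z \in \mf p^l$ we have $(1+z)^{-1} x' \equiv (1-z) x'$ modulo $\mf o$.
So the integral over $s (1 + \mf p^l)$ vanishes unless $|s^2 - x'/x| \leq q^{l-k}$.

Any two units $s_1,s_2$ with that property satisfy $|s_1 - s_2| \, |s_1 + s_2| \leq q^{l-k}$. If
char$(F) \neq 2$, then $s_2$ lies within distance $q^{l-k} / |2|$ of $\pm s_1$. If char$(F) = 2$, then
it lies within distance $q^{(l-k)/2}$ of $s_1$. In both cases these units form a set of measure
$\ll q^{-k \eta}$.
\end{proof}

\begin{lem}\label{lem:3.2}
Let $C \subset G$ be compact and let $\theta < \eta / \kappa$. For $g \in G_0$:
\[
\int_{U^- \times U} 1_C (vgu) \, h(u)^{-\eta} \, dv \, du \; \ll \; D(g)^{\theta - 1} .
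\]
\end{lem}
\begin{proof}
Write $g = v_0 m u_0$ and substitute $u_0^{-1} u$ for $u$. By \eqref{eq:1.5} the integral is bounded by
a constant times the integral of $h(u_0^{-1} u)^{-\eta}$ over the $u$ with $H(u) \asymp D(g)^{-1}$.
Apply Proposition \ref{prop:2.3}.
\end{proof}

For functions $j$ and $\phi$ on $G$ we write $\langle j, \phi \rangle = \int_G j \overline{\phi} \, dg$.
We will also need the truncated Kloosterman integrals
\[
O_{f,n} (g) = \int_{U^- \times U(n)} f(vgu) \, \xi^- (v)^{-1} \xi (u)^{-1} \, dv \, du .
\]
These are locally constant functions on the whole of $G$.

\begin{thm}\label{thm:3.3}
Let $f \in C_c^\infty (G)$.
\enuma{
\item $O_f (g) \ll D(g)^{\theta - 1}$ on $G_0$, for every $\theta < \eta / \kappa$. In particular
$O_f$ is locally integrable on $G$.
\item $\lim_{n \to \infty} \langle O_{f,n}, \phi \rangle = \langle O_f, \phi \rangle$ for all
$\phi \in C_c^\infty (G)$.
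}
\end{thm}
\begin{proof}
Choose $r$ such that $f$ and $\phi$ are invariant under $\mf c_s$ for all
$s \in S = (1 + \mf p^r)^\Delta$. These automorphisms preserve the Haar measures on $G, U^-$ and
$U(n)$. For a function $j$, let $j^S (g)$ be the average of $j(\mf c_s g)$ over $s \in S$. Substituting
$(\mf c_s v, \mf c_s u)$ for $(v,u)$, we obtain
\[
O_{f,n}^S (g) = \int_{U^- \times U(n)} f(vgu) \, k(v,u) \, dv \, du ,
\]
where $k(v,u)$ is the average of $\xi^- (\mf c_s v)^{-1} \xi (\mf c_s u)^{-1}$ over $S$. By
\eqref{eq:1.2} and Lemma \ref{lem:3.1}, $k(v,u) \ll h(u)^{-\eta}$. Then Lemma \ref{lem:3.2} gives
\begin{equation}\label{eq:3.1}
O_{f,n}^S (g) \ll D(g)^{\theta - 1} \qquad \text{uniformly in } g \in G_0 \text{ and in } n .
\end{equation}
For fixed $g \in G_0$ and large $n$ we have $O_{f,n}^S (g) = O_f^S (g)$.\\
(a) For $m \in M$ we have $\mf c_s m = m$, so \eqref{eq:3.1} bounds $O_f (m) = O_f^S (m)$. Both $|O_f|$
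and $D$ are invariant under $U^- \times U$, which gives the bound on $G_0$. Take $\theta > 0$ and apply
Lemma \ref{lem:1.1}.\\
(b) By \eqref{eq:3.1}, Lemma \ref{lem:1.1} and dominated convergence,
\[
\langle O_{f,n}, \phi \rangle = \langle O_{f,n}^S, \phi \rangle \; \longrightarrow \;
\langle O_f^S , \phi \rangle .
\]
The limit equals $\langle O_f, \phi \rangle$, because $O_f$ is locally integrable and $\phi$ is
$S$-invariant.
\end{proof}

\section{The Gelfand--Graev representation and its Hermitian dual}
\label{sec:GG}

For a smooth representation $V$, let $V^\he$ be its smooth Hermitian dual, that is, the space of
smooth conjugate-linear functionals on $V$. We consider the Gelfand--Graev representation
\[
\mc V = \ind_{U^-}^G (\xi^-), \qquad \text{with} \qquad \mc V^\he = \Ind_{U^-}^G (\xi^-) ,
\]
as in \cite[\S 2.1]{BuHe} and \cite[\S 6]{OpSo}. The pairing is
$\langle W, \Phi \rangle = \int_{U^- \backslash G} W \overline{\Phi}$. For a compact open subgroup $K$, it
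identifies $(\mc V^\he)^K$ with the space of all conjugate-linear functionals on $\mc V^K$. The map
\[
\mc P : C_c^\infty (G) \to \mc V, \qquad \mc P f (g) = \int_{U^-} f(vg) \xi^- (v)^{-1} dv
\]
is surjective, and identifies $\mc V$ with the $(U^-,\xi^-)$-coinvariants of $C_c^\infty (G)$ for left
translations. We have $\langle W, \phi \rangle = \langle W, \mc P \phi \rangle$ for $W \in \mc V^\he$ and
$\phi \in C_c^\infty (G)$.

Elements of $\mc V^\he$ may grow arbitrarily fast. The next result shows that this growth has no
effect on their averages over $U$.

\begin{prop}\label{prop:4.1}
Let $K \subset G$ be a compact open subgroup. There is an $n_0$ such that, for every compact set
$C \subset G$, there is a compact set $C' = C'K$ with the following property. If $W \in (\mc V^\he)^K$
vanishes on $C'$, then $e_{n_0} W$ vanishes on $CU$.
\end{prop}
\begin{proof}
Cover $\Omega$ by finitely many cosets $g_i K$. Any $W \in (\mc V^\he)^K$ is a locally finite linear
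combination of functions $W_{a,i} = \mc P (1_{a g_i K})$ with $a \in A$, one for each double coset
$U^- a g_i K$ on which $W$ is nonzero. So it suffices to find $n_0$ such that
\begin{equation}\label{eq:4.1}
e_{n_0} W_{a,i} \text{ does not vanish on } CU
\end{equation}
forces $a$ to lie in a compact set $A_C$. Then we can take $C' = \bigcup_i A_C \, g_i K$.

If $W_{a,i} \neq 0$, then $\xi^-$ is trivial on $a (U^- \cap g_i K g_i^{-1}) a^{-1}$. By \eqref{eq:1.2}
that implies
\begin{equation}\label{eq:4.2}
|\beta (a)| \gg 1 \qquad \text{for all } \beta \in \Delta .
\end{equation}
For $\alpha \in \Delta$, let $Q_\alpha = L_\alpha N_\alpha$ be the standard parabolic subgroup whose Levi
factor has simple roots $\Delta \setminus \{\alpha\}$. By Lemma \ref{lem:1.2} there are $n_0$ and compact
open subgroups $N_{\alpha,0}^- \subset N_\alpha^-$ such that all the functions
\[
f_{i,\alpha} (g) = \int_{N_{\alpha,0}^-} \int_{U(n_0)} 1_{g_i K} (vgu) \xi (u)^{-1} du \, dv
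\]
have compact support in $Q_\alpha^- U$. Hence $D_{Q_\alpha} \gg 1$ on the support of $f_{i,\alpha}$.

Assume \eqref{eq:4.1}. On $N_\alpha^-$ the character $\xi^-$ equals $\psi \circ x_\alpha^-$. So if
$|\alpha (a)|$ exceeds a suitable constant, then $\xi^-$ is trivial on $a N_{\alpha,0}^- a^{-1}$. In that
case $e_{n_0} W_{a,i}$ is a multiple of $\mc P (g \mapsto f_{i,\alpha} (a^{-1} g))$. By \eqref{eq:1.3},
$D_{Q_\alpha} \gg \delta_{Q_\alpha} (a)^{1/2}$ on the support of this function, while $D_{Q_\alpha}$ is
bounded on $CU$. Thus $\delta_{Q_\alpha} (a) \ll 1$. On the other hand,
\[
\delta_{Q_\alpha}(a) = \prod\nolimits_{\beta \in \Delta} |\beta (a)|^{k_\beta} \qquad
\text{with all } k_\beta \geq 0 \text{ and } k_\alpha > 0 .
\]
With \eqref{eq:4.2} we conclude that $|\alpha (a)| \asymp 1$ for all $\alpha \in \Delta$.

Finally, $e_{n_0} W_{a,i}$ is supported in $U^- a g_i K U(n_0)$. So \eqref{eq:4.1} also implies
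$|\chi (a)| \asymp 1$ for each rational character $\chi$ of $G$. These characters and $\Delta$ span
$X^* (A) \otimes \Q$, so $a$ lies in a compact set.
\end{proof}

\begin{thm}\label{thm:4.2}
Let $W \in (\mc V^\he)^K$.
\enuma{
\item For $g \in G_0$, the integral of $W(gu) \xi (u)^{-1}$ over a compact open subgroup of $U$ takes
one value $j_W (g)$ for all sufficiently large subgroups.
\item For every compact $C \subset G$ there is an $f \in C_c^\infty (G)$ with $j_W = O_f$ on
$C \cap G_0$. This restriction of $j_W$ depends only on $W |_{C'}$, with $C'$ as in Proposition
\ref{prop:4.1}.
\item The function $j_W$ is locally integrable, and for $\phi \in C_c^\infty (G)$:
\[
\langle j_W, \phi \rangle = \lim_{n \to \infty} \int_{U(n)} \langle R(u) W, \mc P \phi \rangle \,
\xi (u)^{-1} du .
\]
}
\end{thm}
\begin{proof}
Let $W'$ be equal to $W$ on $U^- C'$ and zero elsewhere. Then $W' \in \mc V^K$, so $W' = \mc P f$ for
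some $f \in C_c^\infty (G)$. By Proposition \ref{prop:4.1}, $e_{n_0} W = e_{n_0} W'$ on $CU$. For
$g \in C$ and any compact open subgroup $U' \supset U(n_0)$ of $U$, it follows that
\[
\int_{U'} W(gu) \xi (u)^{-1} du = \int_{U'} W'(gu) \xi (u)^{-1} du .
\]
If $g \in G_0$ and $U'$ is large, the right-hand side is $O_f (g)$. That proves (a) and (b). For
$U' = U(n)$ the right-hand side is $O_{f,n}(g)$. Take for $C$ the support of $\phi$, then (c) follows from
Theorem \ref{thm:3.3}.
\end{proof}

To see which distributions arise in this way, we need two lemmas on coinvariants. The first is a form
of the finiteness theorem of Bushnell and Henniart \cite[\S 4]{BuHe}.

\begin{lem}\label{lem:4.3}
For every compact open subgroup $K_0 \subset G$ there is a compact open subgroup $K$ such that
$V^K \to V_{U,\xi}$ is surjective for every smooth representation $(\pi,V)$ generated by $V^{K_0}$.
\end{lem}
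\begin{proof}
Choose a compact open subgroup $K_1$ contained in $g K_0 g^{-1}$ for all $g \in \Omega$. As
$G = UA\Omega$, the space $V_{U,\xi}$ is spanned by the images of the vectors $\pi (a) \zeta$ with
$a \in A$ and $\zeta \in V^{K_1}$. Such an image is zero unless $\xi$ is trivial on
$a (U \cap K_1) a^{-1}$. That forces $|\alpha (a)| \leq b$ for all $\alpha \in \Delta$, where $b \geq 1$
depends only on $K_1$. Let $K$ be the group given by Lemma \ref{lem:1.3} for $K_1$ and $b$. The average
of $\pi (a) \zeta$ over $K \cap U$ lies in $V^K$ and has the same image in $V_{U,\xi}$.
\end{proof}

For irreducible representations, integrals as in the next lemma were studied in
\cite[\S 2]{LaMa2} and \cite[\S 6.3]{SaVe}. We need it for $\mc V$, which is not admissible.

\begin{lem}\label{lem:4.4}
Let $(\pi,V)$ be any smooth $G$-representation and let $\zeta \in V$ have nonzero image in $V_{U,\xi}$.
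There is a smooth linear functional $\zeta^\vee$ on $V$ such that
\begin{equation}\label{eq:4.3}
\int_{U(n)} \zeta^\vee (\pi (u) \zeta) \, \xi (u)^{-1} du
\end{equation}
equals a nonzero constant for all large $n$.
\end{lem}
\begin{proof}
For large $n$, \eqref{eq:4.3} does not change when we replace $\zeta$ by a vector with the same image in
$V_{U,\xi}$.

By \cite[\S 2]{BeDe}, $V$ embeds in a finite direct sum of parabolically induced representations
$I_{Q^-}^G (\sigma)$. Here $Q = LN$ is standard and $\sigma$ is the cuspidal part of the Jacquet module
of $V$ for $Q^-$, which need not have finite length. By the exactness of coinvariants we may assume
that $V = I_{Q^-}^G (\sigma)$. Write $U_L = U \cap L$. As in the proof of Lemma \ref{lem:1.2}, only the
open double coset $Q^- U = Q^- N$ contributes to $V_{U,\xi}$. So we may assume that $\zeta$ is a function
$f$ supported in $Q^- N$, and then
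\[
\Lambda (f) = \int_N f(x) \xi (x)^{-1} dx
\]
has nonzero image in $\sigma_{U_L,\xi}$.

Let $L^1$ be the open subgroup of $L$ generated by all compact subgroups. It contains $U_L$. The
restriction of $\sigma$ to $L^1$ has compactly supported matrix coefficients and is a direct sum of
irreducible representations \cite[\S IV.1 and \S VI.2]{Ren}. Choose an irreducible summand $\sigma_1$ in
which the component of $\Lambda (f)$ has nonzero image in the coinvariants. Matrix coefficients embed
$\sigma_1$ in $C_c^\infty (L^1)$. The $(U_L,\xi)$-coinvariants of the latter space are detected by the
functionals $c \mapsto \int_{U_L} c(lu) \xi (u)^{-1} du$ with $l \in L^1$. By exactness there is a smooth
functional $\lambda$ on $\sigma$ with
\begin{equation}\label{eq:4.4}
\int_{U_L} \lambda (\sigma (u) \Lambda (f)) \, \xi (u)^{-1} du \neq 0 .
\end{equation}
Pick $f^\vee \in I_{Q^-}^G (\sigma^\vee)$, supported in $Q^- N$, with
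$\int_N f^\vee (x) \xi (x) dx = \lambda$. It defines a smooth functional $\zeta^\vee$ on $V$, and
\[
\zeta^\vee (\pi (u) f) = \int_N f^\vee (x') \big( f(x' u) \big) \, dx' \qquad u \in U.
\]
Write $x' u = u_L x$ with $u_L \in U_L$ and $x \in N$. The integrand becomes
$f^\vee (x') (\sigma (u_L) f(x))$. By the cuspidality of $\sigma$, this has compact support in
$(x',u_L,x)$. Further $\xi (u)^{-1} = \xi (x') \xi (u_L)^{-1} \xi (x)^{-1}$. So for large $n$,
\eqref{eq:4.3} equals the left-hand side of \eqref{eq:4.4}.
\end{proof}

\section{Regularity of Bessel distributions}
\label{sec:reg}

We regard distributions as conjugate-linear functionals $\phi \mapsto \langle J, \phi \rangle$ on
$C_c^\infty (G)$. Via $\mc P$, the equivariant distributions are precisely the conjugate-linear
functionals on $\mc V_{U,\xi}$. For instance, every $j_W$ from Theorem \ref{thm:4.2} is one.

Let $\mf S$ be a finite set of Bernstein blocks. The Bernstein decomposition gives
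$\mc V = \mc V_{\mf S} \oplus \mc V'$, where $\mc V_{\mf S}$ is the part of $\mc V$ in these blocks. We say
that an equivariant distribution is \emph{supported on} $\mf S$ if it vanishes on $\mc V'$.

\begin{defn}\label{def:5.1}
Let $\pi$ be a smooth $G$-representation of finite length. Take
$\lambda \in \Hom_{U^-} (\pi, \xi^-)$ and $\mu \in \Hom_U (\pi^\he, \xi)$. The functions
$W_\zeta (g) = \lambda (\pi (g) \zeta)$ define a homomorphism $\pi \to \mc V^\he$. Its transpose is
\[
T : \mc V \to \pi^\he , \qquad (T \Phi)(\zeta) = \overline{\langle W_\zeta, \Phi \rangle} .
\]
The Bessel distribution of $(\pi,\lambda,\mu)$ is $\phi \mapsto \overline{\mu (T \mc P \phi)}$.
\end{defn}

It is equivariant, and supported on the finitely many blocks that meet $\pi^\he$.

\begin{thm}\label{thm:5.2}
Let $\mf S$ be a finite set of Bernstein blocks.
\enuma{
\item There is a compact open subgroup $K \subset G$ such that every equivariant distribution $J$
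supported on $\mf S$ is given by the function $j_W$, for some $W \in (\mc V^\he)^K$.
\item The function $j_W$ is locally constant on $G_0$. For $\theta < \eta / \kappa$ we have
$j_W \ll D^{\theta - 1}$ on every compact subset of $G$, and $j_W$ is locally $L^p$ for
$1 \leq p < \kappa / (\kappa - \eta)$.
}
\end{thm}
\begin{proof}
(a) We have $\mc V^\he = \mc V_{\mf S}^\he \oplus \mc V'^\he$, and $\mc V_{\mf S}^\he$ lies in finitely many
Bernstein blocks. Hence it is generated by its vectors fixed by some compact open subgroup \cite{BeDe}.
Lemma \ref{lem:4.3} provides a $K$ such that
\begin{equation}\label{eq:5.1}
(\mc V_{\mf S}^\he)^K \to (\mc V_{\mf S}^\he)_{U,\xi} \quad \text{is surjective.}
\end{equation}
By Theorem \ref{thm:4.2}.c we have a sesquilinear form
\[
B(W,\Phi) = \lim_{n \to \infty} \int_{U(n)} \langle R(u) W, \Phi \rangle \, \xi (u)^{-1} du
\qquad W \in \mc V^\he, \Phi \in \mc V ,
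\]
with $B(W, \mc P \phi) = \langle j_W, \phi \rangle$. It factors through the $(U,\xi)$-coinvariants in both
variables. It vanishes on $\mc V_{\mf S}^\he \times \mc V'$ and on $\mc V'^\he \times \mc V_{\mf S}$.

Fix $\Phi \in \mc V$. By Theorem \ref{thm:4.2}.b, the functional $B(?,\Phi)$ on $(\mc V^\he)^K$ depends
only on the restriction of its argument to finitely many double cosets $U^- g K$. Hence there is a unique
$\Psi (\Phi) \in \mc V^K$ with
\[
B(W,\Phi) = \langle W, \Psi (\Phi) \rangle \qquad \text{for all } W \in (\mc V^\he)^K .
\]
This defines a linear map $\Psi : (\mc V_{\mf S})_{U,\xi} \to \mc V^K$. We claim that it is injective.

Suppose that $\Phi \in \mc V_{\mf S}$ has nonzero image in the coinvariants. Every smooth linear
functional on $\mc V$ has the form $\overline{\langle W, ? \rangle}$ with $W \in \mc V^\he$. For that
functional and $\zeta = \Phi$, the limit of \eqref{eq:4.3} is $\overline{B(W,\Phi)}$. So Lemma
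\ref{lem:4.4} yields a $W$ with $B(W,\Phi) \neq 0$. We may replace $W$ by its component in
$\mc V_{\mf S}^\he$, and then by \eqref{eq:5.1} by a $K$-fixed vector. Thus $\Psi (\Phi) \neq 0$, as claimed.

By the claim, the conjugate-linear functional $J$ on $(\mc V_{\mf S})_{U,\xi}$ is the pullback along $\Psi$
of a conjugate-linear functional on $\mc V^K$. In other words, there is a $W \in (\mc V^\he)^K$ with
$J = B(W,?)$ on $\mc V_{\mf S}$. Replace $W$ by its component in $\mc V_{\mf S}^\he$. Then $J = B(W,?)$ also
holds on $\mc V'$, where both sides vanish. Hence $J = j_W$.\\
(b) Combine Theorem \ref{thm:4.2}.b, Theorem \ref{thm:3.3}.a and Lemma \ref{lem:1.1}.
\end{proof}

Together with Theorem \ref{thm:4.2}.a, this proves Theorem \ref{thm:A}. Some finiteness assumption on $J$
is necessary: integration over $U^- U$, against the characters, is an equivariant distribution that is
not a function.

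\begin{cor}\label{cor:5.3}
Let $\phi \in C_c^\infty (G)$ be such that $O_\phi (m) = 0$ for all $m \in M$. Then
$\langle J, \phi \rangle = 0$ for every equivariant distribution $J$.
\end{cor}
\begin{proof}
There is a finite $\mf S$ with $\mc P \phi \in \mc V_{\mf S}$. Redefining $J$ to be zero on $\mc V'$ does not
change $\langle J, \phi \rangle$, so we may assume that $J$ is supported on $\mf S$. By Theorem
\ref{thm:5.2} and \eqref{eq:1.1},
\[
\langle J, \phi \rangle = \int_M j_W (m) \, \overline{O_\phi (m)} \, \delta (m) \, dm = 0 . \qedhere
\]
\end{proof}

\begin{cor}\label{cor:5.4}
Let $\mf S$ be a finite set of Bernstein blocks and let $C \subset G$ be compact and open. The
restrictions to $C$ of the equivariant distributions supported on $\mf S$ form a finite dimensional space.
\end{cor}
\begin{proof}
All these distributions are of the form $j_W$ with $W \in (\mc V^\he)^K$, for a single $K$. By Theorem
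\ref{thm:4.2}.b, $j_W |_C$ depends linearly on the values of $W$ on the finite set $C' / K$.
\end{proof}

Finally we specialize to irreducible representations. Part (a) below identifies their Bessel
distributions with Bessel functions of the kind constructed in \cite{Bar4,LaMa1}.

\begin{cor}\label{cor:5.5}
\enuma{
\item Let $\pi$ be irreducible. The Bessel distribution of $(\pi,\lambda,\mu)$ equals $j_{W_\zeta}$ for
some vector $\zeta$ of $\pi$.
\item Nonzero Bessel distributions of pairwise inequivalent irreducible representations have linearly
independent restrictions to $G_0$.
}
\end{cor}
\begin{proof}
(a) We may assume that $\lambda \neq 0$, so that $T$ is surjective. By Theorem \ref{thm:4.2}.c the limit
\[
\mu_\zeta (\zeta') = \lim_{n \to \infty} \int_{U(n)} (\pi^\he (u) \zeta')(\zeta) \, \xi (u)^{-1} du
\]
exists for all $\zeta' \in \pi^\he$, and $j_{W_\zeta}$ is the Bessel distribution of
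$(\pi,\lambda,\mu_\zeta)$. The $\mu_\zeta$ form a linear subspace of $\Hom_U (\pi^\he,\xi)$. As $\pi$ is
admissible, Lemma \ref{lem:4.4} shows that they separate the points of $(\pi^\he)_{U,\xi}$, and Lemma
\ref{lem:4.3} shows that this space has finite dimension. So every $\mu$ is of the form $\mu_\zeta$.\\
(b) For finitely many inequivalent $\pi_i$, the nonzero maps $T_i$ combine to a surjection
$\mc V \to \bigoplus_i \pi_i^\he$. Hence the Bessel distributions are linearly independent. By Theorem
\ref{thm:5.2}, any linear combination of them is determined by its restriction to $G_0$.
\end{proof}

\section{Kloosterman sums for Chevalley groups}
\label{sec:Chev}

The constant in Theorem \ref{thm:3.3} depends on $F$. For arithmetic applications one needs uniformity
in $p$. We obtain that by replacing Lemma \ref{lem:2.1} with the Casselman--Shalika formula and Lemma
\ref{lem:3.1} with Weil's bound.

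Let $G$ be a split reductive group over $\Z$, with a pinning that defines the $x_\alpha$ and
$x_\alpha^-$. We take $F = \Q_p$ and $K = G(\Z_p)$, and we give $U(\Z_p)$ and $U^- (\Z_p)$ volume 1. For
$m \in A$ and $a_\alpha, b_\alpha \in \Z_p$, the Kloosterman sum for the long Weyl element is
\[
\mr{Kl}_p (a,b;m) = \int_{U^- \times U} 1_K (vmu) \; \psi \Big( \sum\nolimits_{\alpha \in \Delta}
a_\alpha x_\alpha (u) + b_\alpha x_\alpha^- (v) \Big) \, dv \, du .
\]
This is a finite sum over $U^- (\Z_p) \backslash (K \cap U^- m U) / U(\Z_p)$. That set is empty unless
$m \in \mu (p) A(\Z_p)$ for a sum of positive coroots $\mu$, see \cite{DaRe}. In that case we call
\[
c = D(m)^{-1} = p^{\hgt (\mu)}
\]
the modulus, where ht denotes the height. For $GL_n$, $c$ is the product of the usual $n-1$ moduli.

\begin{thm}\label{thm:6.1}
Suppose that all $a_\alpha$ are nonzero and let $\epsilon > 0$. Then
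\[
|\mr{Kl}_p (a,b;m)| \leq C \, \prod\nolimits_{\alpha \in \Delta} |a_\alpha |_p^{-1/2} \;
c^{1 - 1/(2\kappa) + \epsilon} ,
\]
where $C$ depends only on $\epsilon$ and on the root system of $G$.
\end{thm}
\begin{proof}
In this proof the implied constants are independent of $p$. Let $\epsilon$ be small and put
$t = 1/2 - \epsilon$. The Weil bound for classical Kloosterman sums \cite[Corollary 11.12]{IwKo} shows
that, when $\max (1,|x|,|x'|) = p^k$, the average of $\psi (sx + s^{-1} x')$ over $s \in \Z_p^\times$ is
\[
\ll (k+1) p^{-k/2} \ll p^{-kt} .
\]
The automorphisms $\mf c_s$ with $s \in (\Z_p^\times)^\Delta$ preserve $K$ and fix $m$. We average over
them, as in the proof of Theorem \ref{thm:3.3}. With
$U^\mu = \{ u \in U : \mu (p) u \in U^- K \}$ and \eqref{eq:2.2} we get
\begin{equation}\label{eq:6.1}
\prod_\alpha |a_\alpha|^{1/2} \, \mr{Kl}_p (a,b;m) \ll \int_{U^\mu} h(u)^{-t} du =
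\int \Big( \int_{U^\mu} \xi_y (u)^{-1} du \Big) \, d\nu_t^\Delta (y) .
\end{equation}
Let $\lambda_\alpha \geq 0$ be the valuation of $y_\alpha$. Let $\lambda$ be the dominant coweight with
$\langle \alpha, \lambda \rangle = \lambda_\alpha$ and put $|\lambda| = \sum_\alpha \lambda_\alpha$. Let
$V_\lambda$ be the irreducible representation of the dual semisimple Lie algebra with highest weight
$\lambda$. The Casselman--Shalika formula \cite[Theorem 5.4]{CaSha}, for the adjoint group, says that
\begin{equation}\label{eq:6.2}
\sum_\mu p^{-\hgt (\mu)} \Big( \int_{U^\mu} \xi_y (u)^{-1} du \Big) z^\mu =
\prod_{\beta > 0} \big( 1 - p^{-1} z^{\beta^\vee} \big) \sum_\gamma \dim V_\lambda (\gamma) \,
z^{\lambda - \gamma} ,
\end{equation}
where $\gamma$ runs through the weights of $V_\lambda$.

Every $\lambda - \gamma$ has height at most $\sum_\alpha n_\alpha \lambda_\alpha \leq \kappa |\lambda|$.
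Every coroot has height at most $\kappa$. Indeed, in an irreducible root system with Coxeter number $h_0$
the coroots have height at most $h_0 - 1$, while a maximal chain from $\alpha$ to the highest root
contains $h_0 - 1$ roots that involve $\alpha$.

Expand the product in \eqref{eq:6.2} as a sum over sets $E$ of positive roots. The term for $E$ can only
contribute to $z^\mu$ if $\hgt (\mu) \leq \kappa (|E| + |\lambda|)$, and then it contributes at most
$p^{-|E|} \dim V_\lambda$. The set of $y$ with a given $\lambda$ has measure at most
$\prod_\alpha (\lambda_\alpha + 1) \, p^{-t |\lambda|}$. By Weyl's dimension formula, $\dim V_\lambda$ is
bounded by a polynomial in $|\lambda|$. So there is a $k$, depending only on the root system, such that
\eqref{eq:6.1} is
\begin{align*}
& \ll \; c \sum_{E,\lambda \, : \, |E| + |\lambda| \geq \hgt (\mu) / \kappa} (1 + |\lambda|)^k \,
p^{-t (|E| + |\lambda|)} \\
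& \leq \; c^{1 - (t - \epsilon)/\kappa} \sum_{E,\lambda} (1 + |\lambda|)^k \,
2^{-\epsilon (|E| + |\lambda|)} .
\end{align*}
The last sum converges and does not involve $p$. Rescaling $\epsilon$ finishes the proof.
\end{proof}

The long element Kloosterman sums of $G(\Z)$ are products of such local sums \cite{Ste,DaRe}, and a local
sum with $c = 1$ has absolute value 1. Hence Theorem \ref{thm:6.1} also gives the bound
$\ll \prod_\alpha |a_\alpha|^{1/2} \, c^{1 - 1/(2\kappa) + \epsilon}$ for those, with nonzero integers
$a_\alpha$ and with $c$ the product of the local moduli.

\end{document}
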